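\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Pres}{\langle\ZZ;<,+\rangle}
\newcommand{\Sem}{\mathfrak S_U}
\newcommand{\Bu}{\mathfrak B_U}
\newcommand{\B}{\mathcal B}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\bt}{\mathbf t}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\Bd}{\mathbf{Bd}}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exam}[theo]{Example}

\begin{document}

\title[Automatic expansions of Presburger arithmetic]{Classification of the automatic expansions of Presburger arithmetic}
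\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of B\"uchi and Bruy\`ere, the relations recognized by finite automata in base $k$ are those definable in a single expansion of Presburger arithmetic. We determine all the expansions that finite automata can present. Each has the same definable sets as Presburger arithmetic, as its expansion by the base sequence of a Pisot numeration system, or as the B\"uchi arithmetic of such a system. The proof extends the method of Durand and Rigo, which derives definability from short local periods, to sets that are locally periodic only outside sparse sets. We also show that every automatic presentation of the group $\langle\ZZ;+\rangle$ is equivalent to a Pisot numeration system. In particular the order is regular in every such presentation, which answers a question of Khoussainov.
\end{abstract}

\maketitle

\section{Introduction}

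Let $\nu$ be a bijection from a regular language onto $\ZZ$. A relation on $\ZZ$ is {\em regular} for $\nu$ if it is decided by a finite automaton reading in parallel the words that represent its arguments. We call $\nu$ a {\em presentation} if addition is regular. An expansion of Presburger arithmetic $\Pres$ is {\em automatic} if all its relations are regular for one presentation.

The classical examples are as follows. A {\em Pisot number} is a real algebraic integer $\beta>1$ whose other conjugates have modulus less than $1$. A {\em Pisot system} is a sequence of integers $1=U_0<U_1<\cdots$ satisfying the linear recurrence given by the minimal polynomial of a Pisot number, for instance $U_n=k^n$ or $1,2,3,5,8,\ldots$. Let $V_U(x)$ be the least $U_n$ used in the greedy expansion of $|x|$, with $V_U(0)=1$.

\begin{theo}[\cite{Buchi,BHMV,FS,BH}]\label{th:BH}
Let $U$ be a Pisot system. Signed greedy expansions form a presentation, and its regular relations are those definable in the B\"uchi arithmetic $\Bu=\langle\ZZ;<,+,V_U\rangle$.
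\end{theo}

Between $\Pres$ and $\Bu$ lies the structure $\Sem=\langle\ZZ;<,+,U\rangle$, studied by Semenov \cite{Semenov}, in which $U$ is a unary predicate. We ask whether there is any other automatic expansion. This contains two problems: to find all the structures between $\Pres$ and $\Bu$, and to find all the presentations.

On the first problem, B\`es \cite{Bes} proved in 1997 that a relation which is regular in base $k$, and is not definable in $\Pres$, defines the powers of $k$. Bell, Block Gorman and Schulz \cite{BBS} recently showed that one {\em unary} predicate, regular in base $k$, yields no new structure. To our knowledge, the problem has remained open for relations of higher arity, and also for unary predicates in general Pisot systems. On the second problem, it was not known whether the order must be regular in every presentation. This question of Khoussainov is recorded in \cite{JKSTZ,Stephan}. Further references are given in Section~\ref{sec:related}.

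We solve both problems.

\begin{theo}\label{th:main}
Let $\mathfrak M$ be an automatic expansion of $\Pres$. There is a Pisot system $U$ such that $\mathfrak M$ has the same definable sets as exactly one of
$$\Pres,\qquad \Sem,\qquad \Bu .$$
If the relations of $\mathfrak M$ are regular in a given Pisot system, then that system can be taken for $U$.
\end{theo}

\begin{theo}\label{th:pres}
For every presentation of $\langle\ZZ;+\rangle$, there is a Pisot system with the same regular relations in all arities. In particular, the order is regular in every presentation.
\end{theo}

The trichotomy rests on the method of Durand and Rigo \cite{DR}. They proved that a subset of $\ZZ^d$ is definable in $\Pres$ if and only if its sections are definable and it has $\mathcal O(n^{d-1})$ recurrent blocks of size $n$. A small number of blocks forces short local periods, and the border operation of Muchnik \cite{Muchnik} removes these periods one at a time. We let the periods fail on a {\em sparse} set, that is, a set with polylogarithmic counting function. We then show that a larger set of failures allows one to read digits by first order formulas.

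This also gives the analogue of their theorem for $\Sem$. Let $R^*_X(K)$ be the number of blocks of radius $K$ whose set of occurrences in $X$ is not sparse.

\begin{theo}\label{th:MH}
Let $X\subseteq\ZZ^d$ be regular in a Pisot system $U$. Then $X$ is definable in $\Sem$ if and only if $R_X^*(K)\in\mathcal O(K^{d-1})$ and all sections of $X$ are definable in $\Sem$.
\end{theo}

Section~\ref{sec:frame} contains the notation and the results that we quote, and Section~\ref{sec:ex} gives examples. In Section~\ref{sec:sparse} we locate $\Sem$ among the automatic expansions. Section~\ref{sec:tri} proves the trichotomy inside a Pisot system, together with Theorem~\ref{th:MH}. Section~\ref{sec:pres} proves Theorem~\ref{th:pres}, and so completes the proof of Theorem~\ref{th:main}.

\section{Fixing the framework}\label{sec:frame}

Words are written with the least significant letter first. When several words are read in parallel, they are padded on the right. We write $|u|$ for the length of a word $u$, and $\ell(x)$ for the length of the word representing an integer $x$. Regular relations may also have arguments that are words, or {\em positions}, that is, natural numbers written in unary. Grouping the letters of a presentation $N$ at a time gives a presentation with the same regular relations on $\ZZ$.

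We use four standard facts. See \cite{KN,BG} for the first two, \cite{SYZS,Shallit} for the third and \cite{Buchi} for the last.
\begin{enumerate}
\item[(F1)] Regular relations are closed under first order definitions. A regular set of positions is ultimately periodic.
\item[(F2)] If a regular relation links each tuple of words to finitely many words, then these are longer than the tuple by at most a constant.
\item[(F3)] A regular language of polynomial growth is a finite union of sets of the form $u_0v_1^*u_1\cdots v_r^*u_r$. One can take $r\le1$ if the number of words of each length is bounded. Any other regular language contains a set $p\{a,b\}^*s$ with $a\ne b$ and $|a|=|b|$.
\item[(F4)] A set of tuples of finite subsets of $\NN$ whose characteristic words form a regular language is definable in the weak monadic second order logic of $\langle\NN;<\rangle$.
\end{enumerate}

Let $U$ be a Pisot system, let $\beta$ be its Pisot number and let $g$ be the degree of $\beta$. Write $\Tr$ for the trace of $\QQ(\beta)$ over $\QQ$, applied coordinatewise to vectors. For $\xi\in\QQ(\beta)$ we have $\Tr(\xi\beta^n)=\xi\beta^n+\mathcal O(1)$, and this sequence is a fixed rational combination of $U_n,\ldots,U_{n+g-1}$. There is $\eta>0$ in $\QQ(\beta)$ with $U_n=\Tr(\eta\beta^n)$. Every power $\beta^N$, $N\ge1$, is again a Pisot number of degree $g$.

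For a word $c=c_0\cdots c_{m-1}$ with letters in $\ZZ^d$, put
$$c(t)=\sum_j c_jt^j,\qquad [c]_n=\sum_jc_jU_{n+j}=\Tr\bigl(\eta\beta^nc(\beta)\bigr),\qquad [c]=[c]_0 .$$
The {\em representation} of $\x\in\ZZ^d$ is the word formed by the signed greedy expansions of its coordinates. Pad it with zeros and write it as $cu$ with $|c|=n$. Then $\x=[c]+[u]_n$ and $\|[c]\|<U_n$, where $\|\cdot\|$ is the maximum norm. We call $u$ the {\em upper part} of $\x$ at level $n$.

The regular relations of a fixed Pisot system are called {\em recognizable}. Over any finite alphabet of digits, the relation $[c]=\x$ is regular \cite{FS,BH}. So the words $c$ with $[c]$ in a given recognizable set form a regular language.

Let $\B(\x,K)=\{\y\in\ZZ^d\mid\|\y-\x\|\le K\}$. The {\em block} of $X\subseteq\ZZ^d$ with center $\x$ and radius $K$ is the map $\bt\mapsto 1_X(\x+\bt)$ on $\B(\mathbf 0,K)$. A non-zero vector is a {\em period} of a block if the block takes equal values at any two points of its domain that differ by this vector. A {\em section} of $X$ is a subset of $\ZZ^{d-1}$ obtained by fixing one coordinate.

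\begin{defi}
A set $E\subseteq\ZZ^d$ is {\em sparse} if $\#(E\cap\B(\mathbf 0,K))\in\mathcal O((\log K)^e)$ for some $e$. Let $V$ be a finite set of non-zero vectors. A set $X$ is {\em almost $V$-periodic} if, for every $K$, the centers of the blocks of $X$ of radius $K$ that are not identically zero and have no period in $V$ form a sparse set.
\end{defi}

A recognizable set is sparse exactly when its language of representations has polynomial growth. We quote two more results.

\begin{theo}[\cite{MV}]\label{th:MV}
If $X\subseteq\ZZ^d$ is not definable in $\Pres$, then $\langle\ZZ;<,+,X\rangle$ defines an infinite subset of $\NN$ with unbounded gaps.
\end{theo}

\begin{theo}[\cite{LP}, see also \cite{Tong}]\label{th:NIP}
Let $(r_n)$ be an increasing sequence in $\NN$ that is ultimately periodic modulo every positive integer. Suppose that each combination $\sum_{j\le m}c_jr_{n+j}$ with constant integer coefficients either vanishes for all $n$, or ultimately has constant sign and absolute value greater than $r_{n-\Delta}$ for some $\Delta$. Then the expansion of $\Pres$ by $\{r_n\mid n\in\NN\}$ does not have the independence property.
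\end{theo}

\begin{rema}\label{rem:distinct}
Theorem~\ref{th:NIP} applies to $U$, by the formula for $[c]_n$. In $\Bu$, the relation ``$U_n$ is used in the greedy expansion of $x$'' has the independence property. Moreover $U$ is not ultimately periodic. Thus the three structures of Theorem~\ref{th:main} are distinct.
\end{rema}

Theorem~\ref{th:main} has the following consequences.

\begin{coro}
An automatic expansion of $\Pres$ either does not have the independence property, or defines every relation that is regular in its presentation.
\end{coro}

\begin{coro}
Fix a Pisot system. Given an automaton recognizing $X\subseteq\ZZ^d$, one can decide which case of Theorem~\ref{th:main} holds for $\langle\ZZ;<,+,X\rangle$.
\end{coro}

Indeed, search in parallel for formulas witnessing each of the three cases. Every candidate can be tested because the theory of $\Bu$ is decidable, and exactly one search succeeds.

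A presentation of $\langle\NN;+\rangle$ becomes a presentation of $\langle\ZZ;+\rangle$ when a sign is added. So all our results have counterparts over $\NN$.

\section{Running examples}\label{sec:ex}

In this section $U_n=2^n$.

\begin{exam}
Let $X=\{(x,y)\mid x\in U\text{ or }y\in U\}$, a set definable in $\Sem$. It has at least $n^2$ recurrent blocks of size $n$, coming from the crossings $(2^i,2^j)$. These crossings form a sparse set. Every block that stays away from them has period $(1,0)$ or $(0,1)$, so $X$ is almost $\{(1,0),(0,1)\}$-periodic. This explains why we count blocks with $R^*_X$.
\end{exam}

\begin{exam}
Let $X=\{(x,y)\mid y\in U\text{ and }y\text{ divides }x\}$. Each section is periodic, finite or equal to $U$. Nevertheless $X$ defines $V_U$. Hence a relation cannot be classified by applying the unary theorem of \cite{BBS} to its sections.
\end{exam}

\begin{exam}
Let $T\subseteq\NN$ be the set of integers with an odd number of binary digits $1$, and let $X=T\times\ZZ$. Then $X$ has period $(0,1)$ and $R_X^*(K)\in\mathcal O(K)$. However, $T$ has $R_T^*(K)$ unbounded, so it defines $V_U$. The condition on sections in Theorem~\ref{th:MH} is therefore needed.
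\end{exam}

\begin{exam}[Gray code]
The reflected Gray code, with a sign, is a presentation. Changing the letter in position $j$ reflects the integer inside a dyadic interval of length $2^{j+1}$. The change in value thus depends on the other letters. So the letters of a presentation need not carry weights, and in Section~\ref{sec:pres} we will have to construct weights.
\end{exam}

\section{Definability of sparse sets and of the base sequence}\label{sec:sparse}

Fix a Pisot system $U$. We identify $\ZZ[\beta]$ with $\ZZ^g$ and $\QQ(\beta)$ with $\QQ^g$. Rational linear maps can be used in formulas after clearing denominators. In $\Sem$ we identify an index $n$ with $U_n$. The order on indices and the map $n\mapsto\beta^n\in\ZZ[\beta]$ are then definable.

\begin{lemma}\label{lem:isolate}
Let $\xi\in\QQ(\beta)$. For all large $R$ and all $n\in\NN$, if $\xi\beta^n$ belongs to $1+(\beta^R-1)\ZZ[\beta]$, then $\xi\beta^n=\beta^{qR}$ for some $q\in\NN$.
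\end{lemma}

\begin{proof}
Choose $m\ge1$ with $m\xi\in\ZZ[\beta]$, and write $n=qR+r$ with $q\ge0$ and $|r|\le R/2$. The ideal $(\beta^R-1)\ZZ[\beta]$ contains $m\xi\beta^r-m$ if $r\ge0$, and $m\xi-m\beta^{-r}$ if $r<0$. Since $\beta$ is a Pisot number, this element has norm $\mathcal O(\beta^{R/2})$. The norm of a non-zero element of the ideal is at least a positive constant times $\beta^R$ in absolute value. So for large $R$ we get $\xi\beta^r=1$.
\end{proof}

\begin{lemma}\label{lem:sparse}
Arithmetic progressions of indices and sparse recognizable sets are definable in $\Sem$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:isolate} with $\xi=1$, the indices divisible by $R$ form a definable set for each large $R$. Every progression is a finite union of translates of such a set.

For a non-empty word $v$ we have
\begin{equation}\label{eq:geom}
[v^m]_n=\Tr\Bigl(\eta\,v(\beta)\,\frac{\beta^{n+m|v|}-\beta^n}{\beta^{|v|}-1}\Bigr).
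\end{equation}
Therefore $[u_0v_1^{m_1}u_1\cdots v_r^{m_r}u_r]$ equals a constant plus $\sum_i\Tr(\xi_i\beta^{n_i})$, where the $\xi_i$ are fixed and $n_i=m_1|v_1|+\cdots+m_i|v_i|$. The tuples $(n_i)$ that occur are described by $0=n_0\le n_1\le\cdots\le n_r$ and $n_i\equiv n_{i-1}\pmod{|v_i|}$. We conclude with (F3).
\end{proof}

In an integer base, the next statement is the theorem of B\`es \cite{Bes}. As in his proof, we start from Theorem~\ref{th:MV}.

\begin{prop}\label{prop:base}
If $X$ is recognizable and not definable in $\Pres$, then $U$ is definable in $\langle\ZZ;<,+,X\rangle$.
\end{prop}

\begin{proof}
Let $Y\subseteq\NN$ be given by Theorem~\ref{th:MV}. For $x\ge1$, let $h(x)$ be the least $y\in Y$ such that $Y$ has no element in $(y,y+x]$. The function $h$ is recognizable, so $h(x)\le Cx$ for some $C$, by (F2). Its image $Z$ is infinite and definable, and consecutive elements $z<z'$ of $Z$ satisfy $z'\ge(1+1/C)z$. Hence $Z$ has a bounded number of representations of each length.

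By (F3) and \eqref{eq:geom}, up to a finite set, $Z$ consists of the terms of finitely many distinct sequences
$$z_{i,n}=\kappa_i+\Tr(\xi_i\beta^{Nn}),\qquad 1\le i\le m,$$
with a common $N$ and with $\xi_i>0$. Shifting the indices, we may assume $1\le\xi_i<\beta^N$. For large $n$, the $m$-th successor of $z_{i,n}$ in $Z$ is then $z_{i,n+1}$.

The numbers $(\beta^N-1)\beta^{Nj}$, $0\le j<g$, form a basis of $\QQ(\beta)$. Thus $\xi_i\beta^{Nn}$ is a fixed linear function of the differences $z_{i,n+j+1}-z_{i,n+j}$, $0\le j<g$. It follows that, up to a finite set,
$$\Gamma=\{\xi_1^{-1}\xi_i\beta^{Nn}\mid 1\le i\le m,\ n\in\NN\}$$
is definable. Let $R$ be a large multiple of $N$. By Lemma~\ref{lem:isolate}, the intersection of $\Gamma$ with $1+(\beta^R-1)\ZZ[\beta]$ is $\{\beta^{qR}\mid q\in\NN\}$. The set $U$ is a finite union of linear images of this set.
\end{proof}

\section{Proof of the trichotomy in a Pisot system}\label{sec:tri}

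We keep $U$ fixed and consider a recognizable set $X\subseteq\ZZ^d$, with $d\ge1$.

\subsection{A gap for local periods}

Choose a finite set of digits $D\subset\ZZ^d$ containing all letters of representations. We take it large enough that, for $n\ge1$, each $\bt\in\B(\mathbf 0,2U_n)$ equals $[c]$ for some $c\in D^n$. Four times the bound on greedy digits suffices.

Two words $u,u'\in D^*$ have the same {\em type} if $[cu]\in X\Leftrightarrow[cu']\in X$ for all $c\in D^*$. There are finitely many types, and each is a regular language. For $n\ge1$, the block of center $[u]_n$ and radius $2U_n$ depends only on $n$ and on the type $\tau$ of $u$. Denote it by $W_n(\tau)$, and let $\pi_n(\tau)$ be the least norm of its periods. This is well defined, since any sufficiently long vector is a period.

\begin{lemma}\label{lem:gap}
Either $\pi_n(\tau)$ is bounded, or there is a rational $\varepsilon\in(0,1)$ such that $\pi_n(\tau)\ge\varepsilon U_n$ for all $n$ in an infinite arithmetic progression.
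\end{lemma}

\begin{proof}
Write $\pi_n=\pi_n(\tau)$. The set of pairs $(U_n,\pi_n)$ is definable from $U$ and $X$, so it is accepted by an automaton, with $k$ states say. The representation of $U_n$ is $0^n1$. If $\ell(\pi_n)<n-k$, the run contains a loop on which both tracks are zero. Pumping this loop gives $\pi_{n+i\,k!}=\pi_n$ for all $i\ge0$. Hence these indices $n$ contribute at most $k!$ values. For all other large $n$ we have $\pi_n\ge U_{n-k-1}\ge\varepsilon U_n$, with a fixed $\varepsilon$. If $(\pi_n)$ is unbounded, the indices with $\pi_n\ge\varepsilon U_n$ thus form an infinite set, which is ultimately periodic by (F1).
\end{proof}

We call $\tau$ {\em aperiodic} if $\pi_n(\tau)$ is unbounded. Let $E_n(\tau)$ be the recognizable set of vectors whose upper part at level $n$ has type $\tau$.

\begin{lemma}\label{lem:tame}
Suppose that $E_n(\tau)$ is sparse for all $n\ge1$ and all aperiodic $\tau$. Then $X$ is almost $V$-periodic for some finite $V$, and $R_X^*(K)\in\mathcal O(K^{d-1})$.
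\end{lemma}

\begin{proof}
There is a finite set $V$ such that, for each type $\tau$ that is not aperiodic, every $W_n(\tau)$ has a period in $V$. Given $K$, take the least $n\ge1$ with $U_n\ge K$. Every $\x$ outside a sparse set has an upper part $u$ of such a type $\tau$. Write $\x=[u]_n+\bt$ with $\|\bt\|<U_n$. The block of center $\x$ and radius $K$ is the sub-block of $W_n(\tau)$ centered at $\bt$. So it has a period in $V$.

Let $\bv\in V$ be a period of $W_n(\tau)$. The sub-blocks centered at $\bt$ and $\bt+\bv$ are equal whenever both points lie in $\B(\mathbf 0,U_n)$. Only $\mathcal O(U_n^{d-1})$ points $\bt$ of this box have $\bt+\bv$ outside it. This bounds the number of sub-blocks, and hence $R_X^*(K)$.
\end{proof}

\subsection{Reading digits from blocks}

\begin{lemma}\label{lem:wild}
Suppose that $E_n(\tau)$ is not sparse for some $n\ge1$ and some aperiodic $\tau$. Then $\langle\ZZ;<,+,U,X\rangle$ defines every recognizable relation, and $\limsup R_X^*(K)/K^d>0$.
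\end{lemma}

\begin{proof}
By (F3), the representations of $E_n(\tau)$ include a set $p'\{a,b\}^*s$ with $a\neq b$ and $|a|=|b|$. We may assume $|p'|\ge n$. Deleting the first $n$ letters gives a set $p\{a,b\}^*s$ of words of type $\tau$. Since $[p'as]\ne[p'bs]$, the vector
$$\delta=\eta\beta^{|p|}\bigl(b(\beta)-a(\beta)\bigr)$$
is non-zero.

Let $\varepsilon$ be given by Lemma~\ref{lem:gap}. Choose indices $n_j=n_0+jN$ inside the progression of that lemma, where $n_0$ and $N\ge g$ are large and $|a|$ divides $N$. Replace $a$ by $a^{N/|a|}$ and $b$ by $ba^{N/|a|-1}$. Now $|a|=|b|=N$, and $\delta$ is unchanged. Put $\bw_j=\Tr(\delta\beta^{n_j})\in\ZZ^d$. For $n_0$ and $N$ large enough, the $\bw_j$ are non-zero and
\begin{equation}\label{eq:tail}
\sum_{i<j}\|\bw_i\|<\tfrac12\varepsilon U_{n_j}\qquad\text{for all }j,
\end{equation}
because the left side is $\mathcal O(\beta^{n_j}/(\beta^N-1))$, with a constant independent of $N$.

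Let $O_j$ be the set of centers at which the block $W_{n_j}(\tau)$ occurs in $X$. The difference of two distinct points of $O_j$ is a period of this block. So these points are at distance at least $\varepsilon U_{n_j}$. For $j\le m$, put $\z_{j,m}=[pa^{m-j}s]_{n_j}$. Replacing some of the factors $a$ by $b$ preserves the type, and therefore
\begin{equation}\label{eq:cantor}
\z_{j,m}+\sum_{j\le i<m}e_i\bw_i\in O_j\qquad\text{for all }e_i\in\{0,1\}.
\end{equation}
By Lemma~\ref{lem:sparse} and \eqref{eq:geom}, the indices $n_j$ and the vectors $\bw_j$ and $\z_{j,m}$ are uniformly definable. So are the sets $O_j$, since one occurrence of the block is centered at $[ps]_{n_j}$.

Given $\x$ and $m$, let $\y_j$ be the point of $O_j-\z_{j,m}$ at distance less than $\frac12\varepsilon U_{n_j}$ from $\x$, if there is one. There is at most one. Consider the first order condition
\begin{quote}
$\y_0,\ldots,\y_m$ exist, $\y_0=\x$, $\y_m=\mathbf 0$, and $\y_j-\y_{j+1}\in\{\mathbf 0,\bw_j\}$ for $j<m$.
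\end{quote}
It implies that $\x=\sum_{i\in S}\bw_i$ for some $S\subseteq\{0,\ldots,m-1\}$. Conversely, for such an $\x$, formulas \eqref{eq:tail} and \eqref{eq:cantor} give $\y_j=\sum_{i\in S,\,i\ge j}\bw_i$. So the condition holds, and $j\in S$ if and only if $\y_j\ne\y_{j+1}$. The pairs $(\x,n_m)$ thus code all finite subsets of $\NN$, with a definable membership relation. We have interpreted the weak monadic second order logic of $\langle\NN;<\rangle$, and the map $S\mapsto\sum_{i\in S}\bw_i$ is definable.

Choose a coordinate in which $\delta$ is non-zero, and let $w_j$ be that coordinate of $\bw_j$, up to a common sign. As $n_0$ is large, $(w_j)$ is positive and increasing, with bounded ratios. By the greedy algorithm there is $B$ such that every integer has the form
\begin{equation}\label{eq:code}
r+\sum_{h=1}^B\Bigl(\sum_{i\in S_h}w_i-\sum_{i\in S_h'}w_i\Bigr),\qquad |r|<w_0,
\end{equation}
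with finite sets $S_h$ and $S'_h$. A fixed multiple of $w_j$ is a fixed integer combination of $U_{n_j},\ldots,U_{n_j+g-1}$. Hence, if $Y\subseteq\ZZ^e$ is recognizable, the data \eqref{eq:code} of the points of $Y$ form a regular language for each choice of the remainders $r$. By (F4) these data are definable, and so is $Y$.

It remains to count blocks. The sums above are distinct, so \eqref{eq:cantor} shows that $O_j$ is not sparse. For each integer vector $\bt\in[0,\varepsilon U_{n_j})^d$, some block of radius $3U_{n_j}$ occurs at a non-sparse subset of $O_j+\bt$. This block contains $W_{n_j}(\tau)$ centered at $-\bt$. Since the points of $O_j$ are $\varepsilon U_{n_j}$ apart, different vectors $\bt$ give different blocks. Therefore $R^*_X(3U_{n_j})\ge(\varepsilon U_{n_j})^d$.
\end{proof}

\subsection{Removing the periods}

Following Muchnik \cite{Muchnik}, let
$$\Bd(X,\bv)=\{\x\in X\mid\x+\bv\notin X\}.$$
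The next proof is the induction of \cite{Muchnik} and \cite[Section~5.3]{DR}, with sparse sets in place of bounded ones.

\begin{lemma}\label{lem:border}
Let $X$ be recognizable and almost $V$-periodic. If its sections are definable in $\Sem$, then so is $X$.
\end{lemma}

\begin{proof}
We use induction on $\#V$. If $V$ is empty, then $X$ is sparse and Lemma~\ref{lem:sparse} applies.

Otherwise take $\bv\in V$. The two sets $\Bd(X,\pm\bv)$ are recognizable. Their sections are Boolean combinations of translates of sections of $X$. Consider a block of $X$ of radius $K+\|\bv\|$. If it is zero or has period $\bv$, then the blocks of both borders with the same center and radius $K$ are zero. If it has another period $\bv'$, then these blocks have period $\bv'$. So both borders are almost $(V\setminus\{\bv\})$-periodic, and they are definable in $\Sem$ by induction.

Choose $i$ with $v_i\neq0$. Each line $\x+\ZZ\bv$ meets the slab $0\le x_i<|v_i|$ in exactly one point $\x_0$. The part of $X$ in this slab is given by finitely many sections. For $m\ge0$, the point $\x_0+m\bv$ lies in $X$ if and only if there is $m'\in[0,m]$ such that
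\begin{itemize}
\item either $m'=0$ and $\x_0\in X$, or $\x_0+m'\bv\in\Bd(X,-\bv)$;
\item no point $\x_0+m''\bv$ with $m'\le m''<m$ lies in $\Bd(X,\bv)$.
\end{itemize}
The case $m\le0$ is symmetric. This defines $X$ in $\Sem$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:MH}]
If $X$ is definable in $\Sem$, then so are its sections. By Remark~\ref{rem:distinct}, the hypothesis of Lemma~\ref{lem:wild} fails, and Lemma~\ref{lem:tame} gives the bound on $R_X^*$. Conversely, this bound excludes the hypothesis of Lemma~\ref{lem:wild}, and Lemmas~\ref{lem:tame} and~\ref{lem:border} apply.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} in a Pisot system]
Suppose that the relations of $\mathfrak M$ are recognizable, and that $\mathfrak M$ is equivalent neither to $\Pres$ nor to $\Bu$. By Proposition~\ref{prop:base}, it defines $U$. By Lemmas~\ref{lem:wild} and~\ref{lem:tame}, each set $X\subseteq\ZZ^d$ definable in $\mathfrak M$ is almost $V$-periodic for some $V$. The sections of $X$ are again definable in $\mathfrak M$. Induction on $d$, starting from the trivial case $d=0$, and Lemma~\ref{lem:border} show that $X$ is definable in $\Sem$.
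\end{proof}

\section{Proof for arbitrary presentations}\label{sec:pres}

Let $\nu:L\to\ZZ$ be a presentation. We do not assume that the order is regular. In this section, words of $L$ are padded with infinitely many symbols $\#$. The {\em tail} of an integer at level $n$ is what remains of its word after the first $n$ letters are deleted.

\subsection{A counting lemma}

Let $A_n=\{x\in\ZZ\mid\ell(x)\le n\text{ and }\ell(-x)\le n\}$. By (F2), there is an integer $\kappa$ such that $A_n+A_n\subseteq A_{n+\kappa}$, and such that $\ell(x)\le n$ implies $x\in A_{n+\kappa}$. In particular, $\#A_n$ grows at least exponentially. We take $\kappa$ larger than the number of states of an automaton for $L$.

\begin{lemma}\label{lem:cluster}
There is $M$ such that, for all large $n$, among any $M$ integers with the same tail at level $n$, two differ by an element of $A_n$.
\end{lemma}

\begin{proof}
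Let $P_n$ be the number of prefixes of length $n$ of padded words of $L$. Each prefix of length $n-3\kappa$ is also a prefix of the word of an integer $x$ with $\ell(x)\le n-2\kappa$. Hence $P_n\le CP_{n-3\kappa}\le C\,\#A_{n-\kappa}$ for some constant $C$.

Suppose that $x_1,\ldots,x_M$ have the same tail and that no two differ by an element of $A_n$. The sets $x_i+A_{n-\kappa}$ are then disjoint. For $t\in A_{n-\kappa}$, run a deterministic automaton for addition on $(x_i,t,x_i+t)$. After $n$ letters, the first track holds the common tail and the second holds only padding. Since a sum has only one representation, the current state determines the tail of $x_i+t$. If there are $Q$ states, we obtain $M\,\#A_{n-\kappa}\le QP_n$, that is, $M\le QC$.
\end{proof}

Call a tuple $(\rho_1,\ldots,\rho_k)$ of words of length $n$ a {\em net} if the following holds. For every integer $x$, with tail $\sigma$ at level $n$, there is $i$ such that $\rho_i\sigma$ is a padded word of $L$ and $x-\nu(\rho_i\sigma)\in A_n$.

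\begin{lemma}\label{lem:net}
For some fixed $k$, there are nets with $k$ words of every large length.
\end{lemma}

\begin{proof}
Take a deterministic automaton for the relation $x-y\in A_n$, reading the words of $x$ and $y$ and the position $n$. Classify tails $\sigma$ by the set of states that accept when $\sigma$ is read on the first two tracks and padding on the third. The number of classes is bounded. For prefixes $\rho,\rho'$ of length $n$, the class of $\sigma$ determines whether $\rho\sigma$ and $\rho'\sigma$ represent integers whose difference lies in $A_n$.

For one tail $\sigma$ in each class, choose a maximal family of prefixes $\rho$ such that the $\rho\sigma$ represent integers with no difference in $A_n$. By Lemma~\ref{lem:cluster} it has fewer than $M$ members. The union of these families is a net. Repeating words makes its size independent of $n$.
\end{proof}

\subsection{Regularity of the order}

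The idea is that pumping a net defines a map that is additive up to a bounded error. On $\ZZ$, such a map is close to multiplication by a real number.

\begin{prop}\label{prop:order}
The order is regular. Moreover, there is $\theta>1$ such that $|x|/\theta^{\ell(x)}$ lies between two positive constants for all $x\ne0$.
\end{prop}

\begin{proof}
Being a net with $k$ words is a regular property, by (F1). Fix deterministic automata for this property, for $L$, and for the relations $x-y\in A_n$ and $x+y-z\in A_n$. Take a very long net. Run the first automaton on it, and run the others on all its words, pairs of words and triples of words, with the letter $1$ on the track of the position. At two different times, all these runs are in the same states.

We obtain factorizations $\rho_i=p_iv_is_i$, where $|p_i|$ and $N=|v_i|\ge1$ do not depend on $i$. For every $j\ge0$, the words $p_iv_i^js_i$ form a net, whose length we denote by $n_j=n_0+jN$. We also have the following property.
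\begin{itemize}
\item[(P)] Take one, two or three words, each beginning with some $p_i$, and insert the corresponding $v_i^j$ after $p_i$ in each. Membership in $L$ is unchanged. For $n\ge|p_i|$, each of the two relations above holds for $n$ before the insertion if and only if it holds for $n+jN$ after it.
\end{itemize}
Write $x_j(i,\sigma)=\nu(p_iv_i^js_i\sigma)$ when this is defined. Whether it is defined does not depend on $j$.

For $x\in\ZZ$ with tail $\sigma$ at level $n_0$, choose $i$ with $x-x_0(i,\sigma)\in A_{n_0}$, and put $T(x)=x_1(i,\sigma)$. Suppose that $x+y=z$. The three integers of the form $x_0(i,\sigma)$ attached to $x$, $y$ and $z$ satisfy the same equation up to an element of $A_{n_0+2\kappa}$. By (P),
$$T(x)+T(y)-T(x+y)\in A_{n_1+2\kappa},$$
and this is a finite set. Consequently $T(x)=\gamma x+\mathcal O(1)$ for a real number $\gamma$. Indeed, the sequence $2^{-m}T(2^mx)$ converges, and its limit is an additive function of $x$ at bounded distance from $T$. Applying (P) to pairs, we also get $x_1(i,\sigma)-T(x_0(i,\sigma))\in A_{n_1}$ for every admissible $i$. Hence, uniformly,
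\begin{equation}\label{eq:quasi}
x_1(i,\sigma)=\gamma\,x_0(i,\sigma)+\mathcal O(1).
\end{equation}

Now fix $x$, and let $\sigma_j$ be its tail at level $n_j$. Choose any indices $i_j$ with $x-x_j(i_j,\sigma_j)\in A_{n_j}$, and put $y_j=x_0(i_j,\sigma_j)$. We have
$$x_j(i_j,\sigma_j)-x_{j+1}(i_{j+1},\sigma_{j+1})\in A_{n_{j+1}+\kappa}.$$
Deleting $j$ copies of the loop from both words gives $y_j-x_1(i_{j+1},\sigma_{j+1})\in A_{n_1+\kappa}$, by (P). With \eqref{eq:quasi}, this yields a constant $C$, independent of $x$ and of the choices, such that
\begin{equation}\label{eq:horner}
|x-y_0|\le C,\qquad |y_j-\gamma y_{j+1}|\le C\quad\text{for all }j .
\end{equation}

If $\ell(x)\le n_j$, then $\sigma_j$ is only padding, so $y_j$ belongs to a fixed finite set. Thus $\#A_{n_j}\in\mathcal O(j\max(1,|\gamma|)^j)$. Since $\#A_n$ grows at least exponentially, $|\gamma|>1$. Summing \eqref{eq:horner}, we find a constant $C'$ with
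$$|x-\gamma^jy_j|\le C'|\gamma|^j\qquad\text{for all }j.$$

Choose $l$ such that $\ell(y)>l$ implies $|y|>C'+1$. For all but finitely many $x$, there is a unique $j$ with $l<\ell(x)-n_j\le l+N$. For this $j$, the integer $y_j$ lies in a fixed finite set and satisfies $|y_j|>C'+1$. So $x$ has the sign of $\gamma^jy_j$, and $|x|/|\gamma|^j$ lies between two positive constants. This proves the second assertion, with $\theta=|\gamma|^{1/N}$.

Finally, the parity of this $j$ and the tail $\sigma_j$, which has finitely many possible values, are regular functions of $x$. For each $i$, the condition $x-x_j(i,\sigma_j)\in A_{n_j}$ is regular too. These data determine the sign of $\gamma^jy_j$. So the set of positive integers is regular.
\end{proof}

\subsection{Proof of Theorem~\ref{th:pres}}

A {\em scale} is a sequence $(w_j)$ of positive integers with two properties. First, $2\le w_{j+1}/w_j\le B$ for some integer $B$. Second, after a suitable grouping of the letters of $\nu$, the relation $x=\sum_je_jw_j$ between binary words $e$ and integers $x$ is regular.

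By taking sums, the same relation is then regular over any finite set of integer digits. The restriction of a scale to an arithmetic progression is a scale. For a word or polynomial $c$, we write $\langle c\rangle_n=\sum_jc_jw_{n+j}$.

\begin{lemma}\label{lem:scale}
There is a scale.
\end{lemma}

\begin{proof}
Let $\phi$ be the morphism into a finite monoid that records two actions of a word $v$. The first is that of $(v,v,1^{|v|})$ in the automaton for $y-x\in A_n$. The second is that of $(v,\#^{|v|},v)$ in the automaton for $x+t=y$.

By (F3), $L$ contains a set $p\{a,b\}^*s$ with $a\ne b$ and $|a|=|b|$. Let $\phi(z)$, with $z\in\{a,b\}^+$, be an idempotent in the minimal ideal of the semigroup $\Sigma=\phi(\{a,b\}^+)$. Then $\phi(z)\Sigma\phi(z)$ is a group, of order $h$ say. So all words $(zuz)^h$, with $u\in\{a,b\}^*$, have image $\phi(z)$. This gives $M$ distinct words $v$ of the same large length $N$ with $\phi(v)=\phi(z)$. Replace $p$ by $pz$ and $s$ by $zs$.

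By Lemma~\ref{lem:cluster}, two of these words, $v_0$ and $v_1$, satisfy $\nu(pv_1s)-\nu(pv_0s)\in A_{|p|+N}$. Inserting $v_0^j$ after $p$ does not change the state of the first automaton. Thus
$$w_j:=\nu(pv_0^jv_1s)-\nu(pv_0^jv_0s)\in A_{|p|+(j+1)N}.$$
When the second automaton checks this equation, the track of $w_j$ holds only padding while $s$ is read. We may therefore insert any $u\in\{v_0,v_1\}^*$ before $s$, and we get $\nu(pv_0^jv_1us)-\nu(pv_0^jv_0us)=w_j$. Changing the factors one at a time, from the last to the first, we obtain
$$\nu(pv_{e_0}\cdots v_{e_{m-1}}s)-\nu(pv_0^ms)=\sum_{j<m}e_jw_j .$$
After grouping letters $N$ at a time, this is the required regular relation.

The $w_j$ are non-zero and distinct, because $\nu$ is injective. So (F2), used in both directions, gives $\ell(w_j)=jN+\mathcal O(1)$ before grouping. By Proposition~\ref{prop:order}, $|w_j|$ has the order of $\theta^{jN}$, and the sign of $w_j$ is ultimately periodic. A subsequence along a suitable progression is a scale, after a possible change of sign.
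\end{proof}

\begin{lemma}\label{lem:classes}
Let $(w_j)$ be a scale and let $H\ge1$. The words with integer digits in $[-H,H]$ fall into finitely many classes with the following property. If $c$ and $c'$ are in the same class, $n\ge1$ and $|\langle c\rangle_n|\le3w_n$, then $\langle c\rangle_n=\langle c'\rangle_n$.
\end{lemma}

\begin{proof}
Let $H'=\max(H,3B)$. Put $c$ and $c'$ in the same class if
$$r+\langle uc\rangle_0=0\iff r+\langle uc'\rangle_0=0$$
for all $|r|<w_0$ and all words $u$ with digits in $[-H',H']$. Finitely many regular languages are involved, so there are finitely many classes. If $|\langle c\rangle_n|\le3w_n$, the greedy algorithm gives $-\langle c\rangle_n=r+\langle u\rangle_0$ for such $r$ and $u$, with $|u|=n$. The same equation then holds for $c'$.
\end{proof}

\begin{lemma}\label{lem:pisot}
There is a scale of the form $w_j=\Tr(\xi\lambda^j)$, where $\lambda$ is a Pisot number, $\xi\in\QQ(\lambda)$, and the trace is that of $\QQ(\lambda)$.
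\end{lemma}

\begin{proof}
We first find a linear recurrence. Take a scale and apply Lemma~\ref{lem:classes} with $H=B$. Choose representatives $c^{(1)},\ldots,c^{(k)}$ of the classes, where $c^{(1)}$ is the one-letter word $1$. Put $f_i(n)=\langle c^{(i)}\rangle_n$ and $I_n=\{i\mid0\le f_i(n)\le w_n\}$. Note that $f_1(n)=w_n$ and $1\in I_n$.

For $n\ge1$ and $i\in I_{n+1}$, divide $f_i(n+1)$ by $w_n$, with quotient $q\in[0,B]$. The remainder is the value at level $n$ of the word $(-q)c^{(i)}$. If $c^{(i')}$ represents the class of this word, then $i'\in I_n$ and
$$f_i(n+1)=q\,f_1(n)+f_{i'}(n).$$
The set $I_n$ and the quotients $q$ are determined by finitely many regular conditions on $n$, so they are ultimately periodic. Along a suitable progression, the non-negative vector $(f_i(n))_{i\in I_n}$ is thus multiplied at each step by a fixed non-negative integer matrix.

For a suitable power $A$ of this matrix, each entry of $A^j$ is ultimately zero or asymptotic to some $Cj^e\lambda^j$, with $C,\lambda>0$. This is a standard consequence of the Perron--Frobenius theorem, see \cite{SS}. Passing to a progression, we may therefore assume that $(w_j)$ satisfies a monic integer recurrence and that $w_{j+1}/w_j$ tends to some $\lambda\ge2$.

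Let $P$ be the monic generator of the ideal of rational polynomials $c$ such that $\langle c\rangle_n=0$ for all large $n$. Then $P$ has integer coefficients, $P(0)\ne0$ and $P(\lambda)=0$. We claim that every root $\alpha$ of $P(t)/(t-\lambda)$ has modulus less than $1$.

Suppose that $|\alpha|\ge1$. Define polynomials by $c_0=1$ and $c_{i+1}(t)=tc_i(t)-q_i$, with integers $q_i$ to be chosen. Put $y_i=c_i(\lambda)$, and let $\zeta_i$ be the value at $\alpha$ of the polynomial $(c_i(t)-y_i)/(t-\lambda)$. Then $\zeta_0=0$ and
$$\zeta_{i+1}=\alpha\zeta_i+y_i,$$
which does not depend on $q_i$. So we can choose $q_i$ such that $1\le|y_{i+1}|\le2$ and $y_{i+1}\operatorname{Re}(\alpha\zeta_{i+1})\ge0$. This gives $|q_i|\le2\lambda+2$ and $|\zeta_{i+1}|^2\ge|\zeta_i|^2+1$ for all $i$.

The number $\zeta_i$ depends only on $c_i$ modulo $P$. Hence the $c_i$ are pairwise incongruent modulo $P$. On the other hand, their coefficients are bounded, and each satisfies $|\langle c_i\rangle_n|\le3w_n$ for large $n$. By Lemma~\ref{lem:classes}, two of them have the same value at all large levels. These two are congruent modulo $P$, a contradiction.

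The claim and $P(0)\neq0$ show that $P$ is irreducible and that $\lambda$ is a Pisot number. After dropping finitely many terms, the scale satisfies the recurrence given by $P$, so it has the stated form.
\end{proof}

We can now conclude. Let $g$ be the degree of $\lambda$. Choose $\eta>0$ in $\QQ(\lambda)$ such that $\Tr(\eta)=1$ and all $\Tr(\eta\lambda^j)$ are integers. If $g=1$, take $\eta=1$. If $g\ge2$, prescribe the first $g$ traces to be $1,m,0,\ldots,0$. Then $\eta$ is a non-constant affine function of $m$, and some $m\in\ZZ$ makes it positive. For large $N$, the sequence $U_j=\Tr(\eta\lambda^{Nj})$ is a Pisot system.

A fixed multiple of $U_j$ is a fixed integer combination of $w_{Nj},\ldots,w_{Nj+g-1}$. So, after grouping letters, the relation $x=\sum_jc_jU_j$ is regular for $\nu$ over any finite set of digits. The language of greedy expansions is regular, so the conversion between $\nu$ and these expansions is regular. By (F1), the two presentations have the same regular relations. This proves Theorem~\ref{th:pres}. Together with Section~\ref{sec:tri}, it proves Theorem~\ref{th:main}. \qed

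\section{Related works}\label{sec:related}

\subsection{Expansions of Presburger arithmetic}

Muchnik's criterion \cite{Muchnik} and the complexity criterion of \cite{DR} describe the sets definable in $\Pres$. Theorem~\ref{th:MH} treats the next structure, for recognizable sets. For $d=1$ and $U_n=k^n$, the trichotomy is due to Bell, Block Gorman and Schulz \cite{BBS}; our proof does not use their result.

Two earlier ideas lie behind Lemma~\ref{lem:wild}. Locating a point in the hierarchy of a substitution from the block around it is the principle of Moss\'e's recognizability theorem \cite{Mosse}. Interpreting monadic second order logic from families of separated sets at all scales is familiar for expansions of the real line, see Hieronymi and Walsberg \cite{HW}.

\subsection{Numeration systems and automatic groups}

Berend and Frougny \cite{BF} proved that normalization in a real base is computable by finite automata over every digit alphabet only if the base is a Pisot number. Frougny and Solomyak \cite{FS} studied the corresponding question for linear numeration systems. Lemma~\ref{lem:pisot} follows this line of argument. In those works the weights are given, whereas here they come from Proposition~\ref{prop:order} and Lemma~\ref{lem:scale}.

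Theorem~\ref{th:pres} applies in particular to the abstract numeration systems of Lecomte and Rigo \cite{LR}. Addition is recognizable in such a system if and only if the system has the same recognizable relations as some Pisot system.

The small doubling of the sets $A_n$ is also the starting point of Tsankov's proof \cite{Tsankov} that $\langle\QQ;+\rangle$ has no automatic presentation. The description of almost additive maps on $\ZZ$ by real numbers is classical, see \cite{ACampo}.

\subsection{Final comments}

The structures $\Sem$ and $\Bu$ depend only on the class of $\beta$ under multiplicative dependence, and each determines this class. Indeed, let $U'$ be another Pisot system, with Pisot number $\beta'$. If the set $U'$ is recognizable in $U$, the description of $Z$ in the proof of Proposition~\ref{prop:base} applies to it and gives $\beta'^m=\beta^N$ for some $m,N\ge1$. Conversely, this equality makes each sequence $(U'_{mn+r})_n$ a fixed rational combination of $U_{Nn},\ldots,U_{Nn+g-1}$. Then $U'$ is definable in $\Sem$ and the conversion between the two systems is regular, and the same holds with their roles exchanged. Up to definability, the proper automatic expansions of Presburger arithmetic are therefore exactly two for each class of Pisot numbers.

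Theorem~\ref{th:pres} is specific to rank one. Nies and Semukhin \cite{NS} constructed an automatic presentation of $\ZZ^2$ in which no non-trivial cyclic subgroup is regular. For $\ZZ^d$, the number $\gamma$ in Proposition~\ref{prop:order} becomes a real matrix. We do not know which matrices occur, nor how to classify the automatic expansions of $\langle\ZZ^d;+\rangle$.

\end{document}
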